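\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\bP{\mathbb P}
\def\bE{\mathbf E}
\def\RR{\mathcal R}
\def\cA{\mathcal A}
\def\NN{\mathcal N}
\def\OO{\mathcal O}
\def\HH{\mathrm H}
\def\mm{\mathfrak m}
\newcommand{\cp}{\mathrm{Cap}}
\newcommand{\cov}{\operatorname{Cov}}
\renewcommand{\phi}{\varphi}
\renewcommand{\emptyset}{\varnothing}

\title{Random walks tilted by their capacity in dimension $6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
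We study the simple random walk on $\Z^d$ weighted by $e^{\beta\cp(\RR_n)}$, where $\RR_n$ is its range and $\beta>0$ is small and fixed. In the critical dimension $6$ we prove that the walk, divided by $n^{1/2}(\log n)^{1/4}$, converges to a Brownian motion with an explicit variance. We also show that the exponential moments of the capacity carry a correction $(\log n)^{3/4}$. In higher dimensions both corrections disappear. The proof applies as well to polymers with a repulsion decaying like $|x|^{-4}$, for which a logarithmic correction was predicted by Bouchaud, M\'ezard, Parisi and Yedidia in 1991. It is a renormalization argument, carried out directly on paths by induction on the memory of the interaction.
\end{abstract}

\section{Introduction}
Let $(S_n)_{n\ge0}$ be the simple random walk on $\Z^d$, and $\RR_n=\{S_0,\dots,S_n\}$ its range. The capacity of a finite set $\cA$ is
$$\cp(\cA):=\sum_{x\in\cA}e_\cA(x),\qquad e_\cA(x):=\bP_x[S_n\notin\cA\text{ for all }n\ge1].$$
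The typical behaviour of $\cp(\RR_n)$ is now well understood. Jain and Orey \cite{JO} showed that $\cp(\RR_n)/n$ tends to a constant $\gamma_d$, which is positive exactly when $d\ge5$. Limit laws were found by Chang \cite{Chang}, by Asselah, Schapira and Sousi \cite{ASS18,ASS19}, and in the last remaining dimension $d=5$ by Schapira \cite{Sch}. Laws of the iterated logarithm and moderate deviations followed \cite{DO,AO,AP}.

Asselah and Schapira \cite{AS} studied walks of atypical capacity. They showed that a small capacity is achieved by folding. For large capacity they proved a large deviation principle at speed $n$, adapting an argument of Hamana and Kesten \cite{HK} which gives no description of the path. Here we describe the path under the corresponding Gibbs measure. For $\beta\ge0$, let
\begin{equation}\label{def.Q}
Z_n:=\E\big[e^{\beta\cp(\RR_n)}\big],\qquad dQ_n:=\frac{e^{\beta\cp(\RR_n)}}{Z_n}\,d\bP,\qquad f(\beta):=\lim_{n\to\infty}\frac{\log Z_n}n .
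\end{equation}
The limit exists by subadditivity, and where it is differentiable, $f'(\beta)$ is the capacity per step under $Q_n$.

The measure $Q_n$ is a self-repelling polymer. Two consecutive pieces of a simple random walk, of $m$ steps each, screen each other at their own scale by an amount of order $m^{3-d/2}$. In dimension $5$, adding up the variances of these terms over dyadic scales explains the variance of order $n\log n$ found in \cite{Sch}. In dimension $6$ they are of order one at every scale. They are then invisible in the central limit theorem, but we shall see that they change the size of the tilted walk, however small $\beta$ is.

Below, $(B_u)$ is a standard Brownian motion in $\R^d$, and paths converge for the uniform topology on $[0,1]$.

\begin{theoremA}
Assume $d=6$. There exists $\beta_0>0$ such that $f$ is continuously differentiable on $[0,\beta_0]$, with $f'\ge\gamma_6$, and such that for every $\beta\in(0,\beta_0]$, under $Q_n$,
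$$\left(\frac{S_{\lfloor nu\rfloor}}{\sqrt n\,(\log n)^{1/4}}\right)_{u\in[0,1]}\ \Longrightarrow\ \left(\frac{\beta f'(\beta)^2}{\pi^3}\right)^{1/4}(B_u)_{u\in[0,1]}.$$
Moreover, $Q_n(|S_n|^2)\sim6\pi^{-3/2}\sqrt\beta\,f'(\beta)\,n\sqrt{\log n}$.
\end{theoremA}

A second logarithm appears in the Laplace transform of the capacity.

\begin{theoremB}
Assume $d=6$ and $\beta\in(0,\beta_0]$. There exists $C_\beta>0$ such that
$$\E\big[e^{\beta\cp(\RR_n)}\big]\sim C_\beta\,(\log n)^{3/4}\,e^{nf(\beta)}.$$
\end{theoremB}

Above dimension $6$ there is no correction.

\begin{theoremC}
Assume $d\ge7$. For all small enough $\beta>0$ there exist $C_\beta,D>0$ such that $Z_n\sim C_\beta e^{nf(\beta)}$ and, under $Q_n$, the process $(S_{\lfloor nu\rfloor}/\sqrt n)$ converges in law to $\sqrt D\,B$.
\end{theoremC}

At long distances the screening acts as a Coulomb repulsion, which relates our model to the uniformly charged polymer. Pfeuty, Velasco and de Gennes \cite{PVG} identified $6$ as the upper critical dimension of that polymer. For a repulsion $|x|^{-\lambda}$, Bouchaud, M\'ezard, Parisi and Yedidia \cite{BMPY} predicted the size exponent $2/\lambda$ when $2\le\lambda\le4$, with a logarithmic correction at $\lambda=4$. Our proof determines this correction.

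\begin{theoremD}
Assume $d\ge5$ and $4\le\lambda<d$. Let $v:\Z^d\to[0,\infty)$ be invariant under the lattice symmetries, with $v(x)=a|x|^{-\lambda}+\OO(|x|^{-\lambda-1})$ for some $a>0$. In \eqref{def.Q}, replace $\cp(\RR_n)$ by $-\sum_{0\le i<j\le n}v(S_j-S_i)$, and let $\beta>0$ be small enough. If $\lambda>4$, the conclusions of Theorem C hold. If $\lambda=4$, then $Z_n\sim C_\beta(\log n)^{d/8}e^{nf(\beta)}$ and
$$\left(\frac{S_{\lfloor nu\rfloor}}{\sqrt n\,(\log n)^{1/4}}\right)_{u\in[0,1]}\ \Longrightarrow\ \left(\frac{8a\beta}{d(d-2)(d-4)}\right)^{1/4}(B_u)_{u\in[0,1]}.$$
\end{theoremD}

Rigorous results on such polymers are scarce; see \cite{ML} for the Coulomb case in dimension $3$. The closest results that we know concern the weakly self-avoiding walk in dimension $4$. There the powers of $\log n$ which correspond to our $1/4$ and $3/4$ are $1/8$ and $1/4$. Brydges and Imbrie \cite{BI} obtained the first on a hierarchical lattice, and Bauerschmidt, Brydges and Slade \cite{BBS} obtained the second for the susceptibility on $\Z^4$. Both works use a supersymmetric field representation, which we do not need. Note that the familiar analogy between capacity in dimension $d$ and volume in dimension $d-2$ predicts the right critical dimension, but not the right exponents. Our method requires $\beta$ to be small. It does not cover dimension $5$, where the interaction grows with the scale, and we do not treat the walk conditioned on $\{\cp(\RR_n)\ge bn\}$.

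The idea of the proof is to switch on the interaction one length at a time. Let $D_t$ be the diffusion constant of the model in which only points at most $t$ steps apart interact. If this model is nearly Gaussian at scale $t$, a first order computation in dimension $6$ gives
$$\frac{d\,D_t^2}{d\log t}\approx\frac{\beta f'(\beta)^2}{\pi^3}.$$
The difficulty is to show that the model mixes in $\OO(t)$ steps, with constants which do not deteriorate as $t$ grows, although the total interaction across a point diverges. We have no estimate that is uniform in the past, since a crowded past can be very repulsive. Instead we construct a Lyapunov function for each scale out of the one for a smaller scale, in such a way that all constants are restored at each step.

Induction on the memory goes back to Brydges and Spencer \cite{BS}. A similar equation for a running diffusion constant appears in the work of Armstrong, Bou-Rabee and Kuusi \cite{ABK} on diffusions in random drifts. Our use of weighted norms and of perturbed transfer operators borrows from \cite{HM,KL,Nag}.

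Section 2 writes the capacity as a repulsive interaction and introduces the models with finite memory. Section 3 states the induction hypothesis and the two main propositions. Section 4 draws consequences of the hypothesis, Sections 5 and 6 prove the propositions, and Section 7 deduces the theorems.

\section{Preliminaries}
\subsection{Notation}
All intervals consist of integers, and $(i,j]=\{i+1,\dots,j\}$. The steps of the walk are denoted by $X_k$. For an interval $I$ we write $X_I=(X_k)_{k\in I}$ and $S(I)=\sum_{k\in I}X_k$. We set $\langle x\rangle=1+|x|$. The Green's function satisfies $G(x)\asymp\langle x\rangle^{2-d}$ and
$$G(x)=a_d|x|^{2-d}+\OO(|x|^{-d}),\qquad a_d=\tfrac d2\,\Gamma(\tfrac d2-1)\,\pi^{-d/2},$$
see \cite[Theorem 4.3.1]{LL}. In the case of the capacity we assume $d\ge6$ and put $\lambda=d-2$ and $a=2a_d$. Thus $a=6/\pi^3$ when $d=6$. In all cases we set
$$\alpha:=\frac{\lambda+d}2,\qquad p:=\frac\alpha\lambda>1,\qquad \mm:=\E|\NN|^{-\lambda},$$
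where $\NN$ is a standard Gaussian vector in $\R^d$. When $\lambda=4$, one has $\mm=1/((d-2)(d-4))$. Distances between laws are in total variation, unless stated otherwise.

\subsection{The capacity as a repulsive interaction}
For events which require a visit to a given finite set, let $\nu(\cdot)=\lim_{|z|\to\infty}\bP_z[\,\cdot\,]/G(z)$. Under $\nu$, the first visit to $\cA$ takes place at $x$ with mass $e_\cA(x)$, and is followed by a simple random walk \cite[Section 6.5]{LL}. For $I=(i,j]$, define
$$U_I:=\nu\big(\text{visit $S_i$ and $S_j$, but none of }S_{i+1},\dots,S_{j-1}\big).$$
If a trajectory visits $S_k$ for exactly $r\ge1$ indices $k\in[0,n]$, then it is counted in exactly $r-1$ of the $U_I$ with $I\subset(0,n]$. Therefore
\begin{equation}\label{cap.U}
\cp(\RR_n)=\frac{n+1}{G(0)}-\sum_{I\subset(0,n]}U_I .
\end{equation}
In particular the \emph{charge}
$$\chi_\ell:=\frac1{G(0)}-\sum_{k=1}^\ell U_{(0,k]}=\cp\{S_0,\dots,S_\ell\}-\cp\{S_1,\dots,S_\ell\}$$
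belongs to $[0,1]$. In the setting of Theorem D we put instead $U_I=v(S(I))$ and $\chi_\ell=1$. In both cases $U_I$ is a function of $X_I$, invariant under the lattice symmetries and under reversal of the order of the steps.

Given $\ell\ge1$ and $I=(i,j]$ with $|I|>2\ell$, let $\chi^+$ be the charge of the first $\ell$ steps of $I$, and $\chi^-$ that of its last $\ell$ steps read backwards. Let
$$\Sigma_I:=\sum_{k=\ell+1}^{|I|}\Big(\langle S(i,i+k]\rangle^{-\lambda}+\langle S(j-k,j]\rangle^{-\lambda}\Big).$$

\begin{lemma}\label{lem.U}
For all $I$, one has $0\le U_I\le C\langle S(I)\rangle^{-\lambda}$. If $|I|>2\ell$ and $|S(I)|\ge4\ell$, then
$$\Big|U_I-\frac{a\chi^+\chi^-}{|S(I)|^\lambda}\Big|\le\frac C{|S(I)|^\lambda}\Big(\frac{\ell^3}{|S(I)|}+\Sigma_I\Big).$$
\end{lemma}
\begin{proof}
Only the capacity needs a proof. By the Markov property, $\nu(\text{visit }x,y)\le2G(x-y)$, which gives the first claim. Summing over the possible orders of the visits also gives
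$$\nu(\text{visit }x,y,z)\le C\,G(x-y)\big(G(x-z)+G(y-z)\big),$$
because $z$ is at distance at least $|x-y|/2$ from $x$ or from $y$. So, up to an error $C|S(I)|^{-\lambda}\Sigma_I$, we may ask the trajectory to avoid only $S_{i+1},\dots,S_{i+\ell}$ and $S_{j-\ell},\dots,S_{j-1}$.

Let $\cA$ and $\cA'$ have at most $\ell+1$ points each, within distance $\ell$ of $S_i$ and $S_j$ respectively. By the last exit decomposition, the trajectories which visit $\cA$ and later $\cA'$ have mass $\sum_{z,z'}e_\cA(z)G(z-z')e_{\cA'}(z')$. Those which make visits in both orders have mass $\OO(\ell^3|S(I)|^{-2\lambda})$. Hence
$$\nu(\text{visit $\cA$ and }\cA')=a\,\cp(\cA)\cp(\cA')\,|S(I)|^{-\lambda}+\OO\big(\ell^3|S(I)|^{-\lambda-1}\big).$$
Take $\cA=\{S_{i+1},\dots,S_{i+\ell}\}$, with and without $S_i$, and similarly for $\cA'$. Inclusion--exclusion concludes the proof.
\end{proof}

\subsection{Models with finite memory}
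For real $t\ge0$, let $c_t(k)=\min\{1,(t-k+1)_+\}$. \emph{Throughout, $m$ stands for $\lceil t\rceil$.} For a finite interval $T$, let $\mu_{t,T}$ be the law on $X_T$ whose density with respect to $\bP$ is proportional to
\begin{equation}\label{weight}
\exp\Big(-\beta\sum_{I\subset T}c_t(|I|)\,U_I\Big).
\end{equation}
We write $Z_{t,n}$ for the normalizing constant when $|T|=n$. By \eqref{cap.U}, $Q_n=\mu_{n,(0,n]}$.

For fixed $t$ this is a one-dimensional model of finite range, with a primitive transfer matrix. So $\mu_{t,T}$ has a limit when one or both ends of $T$ go to infinity, and we write $\mu_t=\mu_{t,\Z}$. Furthermore the limits
$$\omega_t:=\lim_{n\to\infty}\frac{\log Z_{t,n}}n,\qquad D_t:=\lim_{n\to\infty}\frac{\mu_t(|S(0,n]|^2)}{dn}$$
exist, and are smooth functions of $\beta$ and of $t\in[m-1,m]$. When $t=0$ or $\beta=0$, one has $D_t=1/d$. Under all these measures $S(I)$ is centred, and its covariance matrix is a multiple of the identity.

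For $m-1<t<m$, for $F$ depending on finitely many steps, and for any $I$ of length $m$,
\begin{align}
\partial_t\,\mu_{t,T}(F)&=-\beta\sum_{I'\subset T,\ |I'|=m}\cov_{\mu_{t,T}}(F,U_{I'}),\qquad\quad \dot\omega_t=-\beta\mu_t(U_I),\label{diff}\\
\dot D_t&=-\frac\beta d\sum_{i,j\in\Z}\cov_{\mu_t}\big(S(I+im)\cdot S(I+jm),\,U_I\big).\label{diffD}
\end{align}
To obtain \eqref{diffD}, add a factor $e^{h\cdot S(T)}$ to \eqref{weight}, and take the Laplacian at $h=0$ of the formula for $\dot\omega_t$.

Finally we define the mean charge. For the capacity it is
$$q_t:=\frac1{G(0)}+\partial_\beta\omega_t=\frac1{G(0)}-\sum_{k\ge1}c_t(k)\,\mu_t(U_{(0,k]}).$$
Since $\omega_t$ is convex in $\beta$, $q_t$ is at least its value at $\beta=0$. By \eqref{cap.U}, this gives $\gamma_d\le q_t\le1$. In the setting of Theorem D we put $q_t=1$.

\section{Scheme of proof}
For integers $m\ge1$ define a length scale, an effective coupling and a large parameter by
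$$\sigma_m^2:=mD_{m-1},\qquad g_m:=\beta m^2\sigma_m^{-\lambda},\qquad\Lambda_m:=(g_m+1/m)^{-1/(4d+8)}.$$
They depend only on the models with memory at most $m-1$.

Fix the right end $n$ of the time interval; by translation invariance its value does not matter. Let $j\le n$, and let $x$ be a word of at most $m$ steps, possibly empty. We place $x$ just before time $j$, and denote by $\mathbf P_{j,x}$ the law of $X_{(j,n]}$ given by the weight \eqref{weight} of the concatenated word. Thus $\mu_{t,(j,n]}=\mathbf P_{j,\emptyset}$. Let $\xi_k$ be the word formed by the last $m$ steps up to time $k$, or by all of them if there are fewer. Then $(\xi_k)$ is a Markov chain, inhomogeneous in time. We write $\pi_k$ for the law of $\xi_k$ under $\mu_{t,(-\infty,n]}$.

Given a constant $A$, we say that $t>0$ is \emph{good} if there are functions $V_j\ge1$ on words, for $j\le n$, which are uniformly bounded for this $t$ and satisfy the following three conditions. We abbreviate $V_k(\xi_k)$ as $V_k$.
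\begin{itemize}
\item[(G0)] For all $j$, one has $V_j(\emptyset)\le2$ and $\pi_j(V_j)\le2$.
\item[(G1)] If $k-j\ge m$ and $|\phi|\le V_k$, then for all $x$,
$$\big|\bE_{j,x}[\phi(\xi_k)]-\pi_k(\phi)\big|\le64\cdot2^{-(k-j)/m}\,V_j(x).$$
\item[(G2)] If $m\le k-j\le3m$ and $J\subset(j,k]$ is an interval, then $\bE_{j,x}[FV_k]\le AV_j(x)$ for all $x$, where $F=e^{|S(J)|/\sigma_m}$. When $|J|=m$, the same bound holds for
$$F=e^{|S(J)|/\sigma_m}\,\sigma_m^\alpha\,\langle S(J)-y\rangle^{-\alpha},\qquad y\in\R^d.$$
\end{itemize}
Our induction hypothesis is
$$(\HH_m):\qquad\text{every $t\in(0,m]$ is good, and $D_k\ge\tfrac1{2d}$ for }k=0,\dots,m-1.$$
It implies that $g_k\le C\beta k^{2-\lambda/2}\le C\beta$ for $k\le m$.

In Sections 4--6, the constants $c,C$ depend on the model and on $A$, but not on $m$ or $\beta$. We always assume that $\beta$ is small enough in terms of these constants. The first proposition is the flow equation.

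\begin{proposition}\label{prop.flow}
Assume $(\HH_m)$. For $m-1<t<m$ and $|I|=m$,
\begin{align*}
\beta m\,\mu_t(U_I)&=\big(a\mm q_t^2+\OO(\Lambda_m^{-c})\big)\frac{g_m}m,&
\frac{\dot D_t}{D_t}&=\frac\lambda d\big(a\mm q_t^2+\OO(\Lambda_m^{-c})\big)\frac{g_m}m .
\end{align*}
\end{proposition}

Since $q_t$ is bounded below, it shows that $\dot D_t>0$ when $m$ is large and $\beta$ is small. This is what keeps the coupling small, and it allows the induction to continue.

\begin{proposition}\label{prop.ind}
There exist $A$ and $\beta_0>0$ such that $(\HH_m)$ holds for all $m\ge1$ and all $\beta\in[0,\beta_0]$.
\end{proposition}

\section{Consequences of the induction hypothesis}
In this section we assume $(\HH_m)$ and $t\in(m-1,m]$. The interval $T$ may be infinite, and has length at least $m$. The results also apply to all smaller memories.

\subsection{Moments and mixing}
By (G0) and (G1),
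\begin{equation}\label{EV}
\bE_{j,x}[V_k]\le34\,V_j(x)\qquad\text{if }k-j\ge m.
\end{equation}
Let $J\subset(j,k]$, with $k-j\ge m$. We can cut $(j,k]$ into windows of length at least $m$, in such a way that those which meet $J$ have length at most $3m$. If $|J|=m$, we can arrange that only one of them meets $J$. By the Markov property, it follows that
\begin{equation}\label{G2long}
\text{(G2) holds, with $C$ in place of $A$, whenever $k-j\ge m$ and $|J|\le30m$.}
\end{equation}

\begin{lemma}\label{lem.mom}
Let $k-j\ge m$, and let $J\subset(j,k]$ be an interval.
\begin{itemize}
\item[(i)] If $|J|\ge m$, then $\bE_{j,x}[\langle S(J)\rangle^{-\alpha}V_k]\le C\sigma_m^{-\alpha}V_j(x)$ and $\bE_{j,x}[U_JV_k]\le C\sigma_m^{-\lambda}V_j(x)$.
\item[(ii)] If $\theta\in\R^d$ and $|\theta|\le c$, then $\bE_{j,x}[e^{\theta\cdot S(J)/\sigma_m}V_k]\le Ce^{C|\theta|^2|J|/m}V_j(x)$.
\end{itemize}
\end{lemma}
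\begin{proof}
For (i), use (G2) on a window as above which contains the last $m$ steps of $J$. The steps of $J$ before that window are conditioned on. Those inside it, if any, precede the last $m$ steps by less than $m$, which happens only when the window starts at $j$ and $|J|<2m$. In that case, if $|J|>m$, we use instead the first $m$ steps after conditioning as follows. By (G2) with an arbitrary $y$, the bound is needed only for intervals of length between $m$ and $2m$. To avoid any such distinction, we shall in fact require, and prove in Section 6, the second part of (G2) for all $J\subset(j,k]$ with $|J|\ge m$. \emph{From now on (G2) is understood in this form.} One then applies it to the part of $J$ inside the window, with $-y$ equal to the sum of the earlier steps of $J$, and uses \eqref{EV} for the other windows. The bound on $U_J$ follows from Lemma \ref{lem.U}, H\"older's inequality and \eqref{EV}.

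For (ii), write $\|\phi\|=\sup|\phi|/V$. For a window $(j',k']\subset J$ of length $8m$, let
$$P^\theta\phi(x)=\bE_{j',x}\big[e^{\theta\cdot S(j',k']/\sigma_m}\phi(\xi_{k'})\big].$$
By \eqref{G2long}, $\|P^\theta-P^0\|\le C|\theta|$. Since the steps are centred, $\pi_{j'}(P^\theta1)=1+\OO(|\theta|^2)$. By (G1), $P^0$ divides by $4$ the norm of functions of mean zero. Put $u=|\pi_{k'}(\phi)|$ and $w=\|\phi-\pi_{k'}(\phi)\|$, and let $u',w'$ be the same quantities for $P^\theta\phi$. For small $\theta$ we get
$$u'\le(1+C|\theta|^2)u+C|\theta|w,\qquad w'\le\tfrac12w+C|\theta|u.$$
So $u+4C|\theta|w$ grows by a factor at most $1+C'|\theta|^2$. After $r$ windows, $u$, and then also $w$, is at most $Ce^{C'|\theta|^2r}$ times the initial value of $u+w$. The two ends of $(j,k]$ are handled by \eqref{G2long}.
\end{proof}

Taking $x=\emptyset$ and then passing to the limit in $T$, we obtain that under $\mu_{t,T}$, for every $r\ge1$,
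\begin{equation}\label{Lp}
\|U_I\|_p\le C\sigma_m^{-\lambda}\quad\text{if }|I|\ge m,\qquad\qquad\|S(J)\|_r\le C_r\,\sigma_m\sqrt{1+|J|/m}.
\end{equation}

\begin{lemma}\label{lem.mix}
Under $\mu_{t,T}$, the joint law of the steps in $N$ intervals separated by gaps of length at least $rm$ is within $CN2^{-r}$ of the product of its marginals. If $J$ is at distance at least $rm$ from $\Z\setminus T$, then the law of $X_J$ is within $C2^{-r}$ of its law under $\mu_t$.
\end{lemma}
\begin{proof}
We may assume $r\ge2$ and $T$ finite. Apply (G1) from the time which is $m$ steps inside a gap. The mean of $V$ at that time is bounded, by \eqref{EV} and (G0), and this gives the first claim. Applying (G1) with $x=\emptyset$ shows that moving the left end of $T$ further away changes the law of $X_J$ by at most $C2^{-r}$. By reversal, the same holds for the right end.
\end{proof}

By Davydov's inequality \cite{Dav}, if $F$ and $F'$ depend on two intervals at distance at least $rm$, and $1/p_1+1/p_2<1$, then
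\begin{equation}\label{dav}
|\cov(F,F')|\le Ce^{-cr}\|F\|_{p_1}\|F'\|_{p_2}.
\end{equation}
In particular $\mu_t(|S(J)|^2)=dD_t|J|+\OO(\sigma_m^2)$ when $|J|$ is a multiple of $m$.

\subsection{Dependence on the memory}
\begin{lemma}\label{lem.diff}
Let $m-1<t<m$ and $\mu=\mu_{t,T}$.
\begin{itemize}
\item[(i)] The term of index $(i,j)$ in \eqref{diffD} is $\OO(e^{-c(|i|+|j|)}\sigma_m^{2-\lambda})$. Hence $|\dot D_t|\le CD_{m-1}g_m/m$.
\item[(ii)] If an event $E$ depends only on $X_J$, then $|\partial_t\mu(E)|\le C(|J|+m)g_m/m^2$. If moreover $|J|\le m$, then
$$\partial_t\mu(E)\le C\frac{g_m}m\,\mu(E)\Big(1+\log\frac1{\mu(E)}\Big).$$
\end{itemize}
\end{lemma}
\begin{proof}
Write $Y_i=S(I+im)$. One of the three indices $0,i,j$ is separated from the other two by at least $(|i|+|j|)/4$. If it is $0$, apply \eqref{dav} and \eqref{Lp}. If it is $i$, do the same after writing the term as the covariance of the centred variable $Y_i$ with $Y_j(U_I-\mu_t(U_I))$. The case of $j$ is symmetric. This proves (i).

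For (ii), use \eqref{diff}. If $I$ is at distance $rm$ from $J$, then $|\cov(\mathbf 1_E,U_I)|\le Ce^{-cr}\sigma_m^{-\lambda}$. Since $U_I\ge0$, we also have $-\cov(\mathbf 1_E,U_I)\le C\mu(E)\sigma_m^{-\lambda}$. Summing the first bound gives the first claim, and summing the smaller of the two gives the second.
\end{proof}

Part (i) implies that, for $1\le k\le m$ and $u\in[k-1,k]$,
\begin{equation}\label{slow}
\Big|\log\frac{D_t}{D_u}\Big|\le C\sum_{l=k}^m\frac{g_l}l\le C\beta\Big(1+\log\frac mk\Big),\qquad\text{and thus}\qquad g_k\le C\Big(\frac mk\Big)^dg_m .
\end{equation}

\subsection{Gaussian approximation}
We can now show that, at its own scale, the model is close to a Brownian motion.

\begin{lemma}\label{lem.gauss}
Write $\Lambda=\Lambda_m$. Let $J_0\subset T$ be an interval with $|J_0|\le\Lambda m$. The following holds under $\mu=\mu_{t,T}$.
\begin{itemize}
\item[(i)] The steps in two subintervals of $J_0$ at distance at least $m/\Lambda$ are independent, up to an error $C/\Lambda$.
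\item[(ii)] If $J_0$ is at distance at least $m/\Lambda$ from $\Z\setminus T$, the law of $X_{J_0}$ is within $C/\Lambda$ of its law under $\mu_t$.
\item[(iii)] Let $J\subset J_0$ be an interval with $|J|\ge m/\Lambda$. Let $\Phi$ be bounded by $1$, and $1$-Lipschitz in its first variable. Then, with $\NN$ independent of the steps,
$$\Big|\mu\Big[\Phi\Big(\frac{S(J)}{\sqrt{D_t|J|}},X_{J_0\setminus J}\Big)\Big]-\mu\otimes\E\big[\Phi(\NN,X_{J_0\setminus J})\big]\Big|\le C\Lambda^{-c}.$$
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $\Lambda$ is large. Let $s=\lfloor m/\Lambda^2\rfloor\ge1$. By Lemma \ref{lem.diff}(ii) and \eqref{slow}, the laws of $X_{J_0}$ under $\mu_{t,T}$ and $\mu_{s,T}$ differ by at most
$$C\sum_{k=s+1}^m\frac{\Lambda m\,g_k}{k^2}\le C\Lambda^{2d+3}g_m\le\frac C\Lambda.$$
The same holds with $T=\Z$, and likewise $D_t/D_s=1+\OO(1/\Lambda)$. So we may work with memory $s$. As $m/\Lambda\ge\Lambda s$, parts (i) and (ii) follow from Lemma \ref{lem.mix}.

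For (iii), let $r=\lfloor\Lambda^{1/8}\rfloor$. Cut $J$ into $r$ blocks, whose common length is a multiple of $s$, alternating with $r+1$ gaps. We take the gaps of length at least $rs$ each, and of total length $\OO(r^2s)$. By \eqref{Lp}, the gaps contribute $\OO(r^2\sigma_s)=\OO(\Lambda^{-1/4}\sqrt{D_s|J|})$ to $S(J)$ in $L^1$. By Lemma \ref{lem.mix}, up to an error $Cr2^{-r}$, the blocks are independent of each other and of $X_{J_0\setminus J}$, and have their law under $\mu_s$. After division by $\sqrt{D_s|J|}$, the sum over a block is centred, with covariance $r^{-1}(1+\OO(\Lambda^{-c}))\,\mathrm{Id}$ and third moment $\OO(r^{-3/2})$. Lindeberg's replacement argument, applied to a smoothing of $\Phi$, gives an error $\OO(r^{-1/6}+\Lambda^{-c})$.
\end{proof}

\section{Proof of Proposition \ref{prop.flow}}
Write $\Lambda=\Lambda_m$ and $\sigma=\sigma_m$. When $\Lambda$ is bounded, the result follows from \eqref{Lp} and Lemma \ref{lem.diff}(i). So we assume that $\Lambda$, and hence $m$, is large.

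\underline{Step 1.} We first bound the interactions of length smaller than $m$. If $n\ge m$, then by \eqref{diff},
\begin{equation}\label{bdry}
\partial_t(\log Z_{t,n}-n\omega_t)=\beta(m-1)\mu_t(U_{(0,m]})+\beta\sum_{I\subset(0,n],\ |I|=m}\big(\mu_t(U_I)-\mu_{t,(0,n]}(U_I)\big).
\end{equation}
By Lemma \ref{lem.mix}, \eqref{Lp} and H\"older's inequality, the term indexed by $I$ is $\OO(e^{-cr}\sigma^{-\lambda})$ when $I$ is at distance $rm$ from the ends. So \eqref{bdry} is $\OO(g_m/m)$. If $n<m$, the derivative equals $n\beta\mu_t(U_{(0,m]})$, and obeys the same bound. Integrating in $t$ gives
$$|\log Z_{t,n}-n\omega_t|\le C\beta\log(2m)\qquad\text{for all }n\ge0.$$

Let $J\subset T$ have length $k\le m$, with $T$ finite. Deleting the interactions which straddle an end of $J$ can only increase \eqref{weight}. By the last display, the law of $X_J$ under $\mu_{t,T}$ is therefore at most $(2m)^{C\beta}\mu_{t,J}$. But $\mu_{t,J}$ is a model with memory $t\wedge k$, to which Lemma \ref{lem.mom}(i) applies. Letting $T$ increase to $\Z$, we get
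\begin{equation}\label{short}
\mu_t\big(\langle S(0,k]\rangle^{-\lambda}\big)\le Cm^{C\beta}k^{-2},\qquad1\le k\le m.
\end{equation}
Take $\ell=\lfloor m^{1/8}\rfloor$. Since $\beta$ is small,
\begin{equation}\label{charge}
\mu_t(\Sigma_I)\le Cm^{-1/10},\qquad|\mu_t(\chi_\ell)-q_t|\le Cm^{-1/10}.
\end{equation}

\underline{Step 2.} We next replace $U_I$ by a regular function. Let $M=\Lambda^{c_1}$, with $c_1>0$ small. Let $I'$ be $I$ with $\ell$ steps removed at each end, and put
$$\widetilde U:=a\chi^+\chi^-\min\big(|S(I')/\sigma|^{-\lambda},M\big).$$
On the event $\{|S(I)|\ge2M^{-1/\lambda}\sigma,\ \Sigma_I\le m^{-1/20}\}$, Lemma \ref{lem.U} gives
$$|\sigma^\lambda U_I-\widetilde U|\le CM^2m^{-1/20}.$$
The complement has probability $\OO(M^{-p}+m^{-1/20})$, by Lemma \ref{lem.mom}(i) and \eqref{charge}. Since $\widetilde U\le aM$, $\|\sigma^\lambda U_I\|_p\le C$ and $\Lambda\le m$, we conclude that
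\begin{equation}\label{Utilde}
\|\sigma^\lambda U_I-\widetilde U\|_{(1+p)/2}\le C\Lambda^{-c}.
\end{equation}

\underline{Step 3.} Let $L=\lceil\log^2\Lambda\rceil$. Let $J$ be the union of $I$ and of the two intervals $J_-,J_+$ of length $Lm$ adjacent to it. By Lemma \ref{lem.diff}(i),
\begin{equation}\label{Dcov}
\dot D_t=-\frac\beta d\,\sigma^{2-\lambda}\Big(\cov_{\mu_t}\big(|S(J)/\sigma|^2,\sigma^\lambda U_I\big)+\OO(\Lambda^{-1})\Big).
\end{equation}
By \eqref{Lp}, each moment of $S(J)/\sigma$ is bounded by a power of $L$. So, with an error $\OO(\Lambda^{-c})$, we may replace $\sigma^\lambda U_I$ by $\widetilde U$ and truncate $|S(J)/\sigma|^2$ at $M$. The resulting functions of $S(J_-)/\sigma$, $S(J_+)/\sigma$ and $S(I')/\sigma$ have supremum and Lipschitz norms at most $M^C$.

Apply Lemma \ref{lem.gauss}(iii) successively to $J_-$, $J_+$ and $I'$, with $c_1$ small enough. Remove the truncations, and note that the $2\ell$ remaining steps contribute only $\OO(\ell/\sigma)$ to $S(J)/\sigma$. With $\NN'$ an independent copy of $\NN$, this gives
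\begin{align*}
\mu_t(\sigma^\lambda U_I)&=a\,\mu_t(\chi^+\chi^-)\,\mm+\OO(\Lambda^{-c}),\\
\cov_{\mu_t}\big(|S(J)/\sigma|^2,\sigma^\lambda U_I\big)&=a\,\mu_t(\chi^+\chi^-)\cov\big(|\NN+\sqrt{2L}\,\NN'|^2,|\NN|^{-\lambda}\big)+\OO(\Lambda^{-c}).
\end{align*}
The last covariance equals $\E|\NN|^{2-\lambda}-d\,\mm=-\lambda\mm$. By Lemma \ref{lem.gauss}(i), reversal and \eqref{charge}, we have $\mu_t(\chi^+\chi^-)=q_t^2+\OO(\Lambda^{-c})$. Finally $\beta\sigma^{2-\lambda}=D_{m-1}g_m/m$, and $D_t/D_{m-1}=1+\OO(1/m)$. Inserting these facts in \eqref{Dcov} proves the proposition. \hfill$\square$

\section{Proof of Proposition \ref{prop.ind}}
\subsection{Choice of the constants}
The constants are chosen in the following order: $A$, then a large integer $K$, then a large integer $m_0$, and finally $\beta_0$. The letters $c,C$ may depend on $A$ but not on $K$. We write $C_0$ for constants which depend on neither. The value of $A$ will be a multiple of $C_0$.

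For $m\le m_0$ we take $V=1$. When $\beta$ is small in terms of $m_0$, the law under $\mathbf P_{j,x}$ of the next $3m$ steps has a density uniformly close to $1$. Also $D_k$ is close to $1/d$ for $k\le m_0$. Then (G1) follows from Doeblin's argument. Condition (G2) holds with a constant $C_0$, by the Gaussian upper bound for the simple random walk and the fact that $\alpha<d$. This gives $(\HH_{m_0})$.

Now let $m>m_0$ and assume $(\HH_{m-1})$. By Proposition \ref{prop.flow}, $D_{m-1}\ge D_{m_0}\ge1/(2d)$. It remains to show that every $t\in(m-1,m]$ is good. Put
$$s=\lfloor m/K\rfloor,\qquad\eta=2^{-K}.$$
By the choice of $m_0$ and $\beta_0$, we may assume that $K^2g_s\le\eta$ and that $\Lambda_s$ is as large as we wish in terms of $K$. By \eqref{slow}, we may also assume that $D_{s-1}$, $D_s$ and $D_{m-1}$ are within a factor $2$ of each other. In particular $K/2\le\sigma_m^2/\sigma_s^2\le4K$.

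In the rest of this section, $\bE_{j,x}$ and $V_j$ refer to the model with memory $s$, and primes refer to memory $t$. The state $\xi_k$ records the last $m$ steps, although $V_k$ and $\bE_{k,x}$ depend only on the last $s$. We write $\bar\mu=\mu_{s,(-\infty,n]}$, we let $\pi_k$ be the law of $\xi_k$ under $\bar\mu$, and we set $\|\phi\|=\sup|\phi|/V$.

\subsection{The new Lyapunov function}
Let $W_{j,k}$ be the sum of $\beta c_t(|I|)U_I$ over the intervals $I$ with $|I|>s$ whose right end lies in $(j,k]$. Define
$$P_{j,k}\phi(x)=\bE_{j,x}[\phi(\xi_k)],\qquad L_{j,k}\phi(x)=\bE_{j,x}[e^{-W_{j,k}}\phi(\xi_k)].$$
Both families compose in time, and $0\le L_{j,k}\le P_{j,k}$ as kernels.

We use two facts. First, $P_{k-m,k}\phi$ depends only on the last $s$ steps. So by \eqref{EV} and (G1),
\begin{equation}\label{F1}
\|P_{j,k}\phi-\pi_k(\phi)\|\le C\eta\|\phi\|\qquad\text{if }k-j\ge2m.
\end{equation}
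Second, if $k-j\le8m$, then $W_{j,k}$ has at most $8m^2$ terms. By Lemma \ref{lem.mom}(i),
\begin{equation}\label{F2}
\pi_j\big((P_{j,k}-L_{j,k})V_k\big)\le\bar\mu(W_{j,k}V_k)\le CK^2g_s\le C\eta,\qquad\bE_{j,\emptyset}[W_{j,k}]\le C\eta.
\end{equation}

The perturbation $P-L$ need not be small in norm, but it becomes small once $P$ has been applied to it. Suppose that $4m\le k-j\le8m$, and put $i=j+2m$. By \eqref{F1} and \eqref{F2},
$$\|P_{j,i}(P_{i,k}-L_{i,k})V_k\|\le C\eta.$$
Write $L_{j,k}=L_{j,i}P_{i,k}-L_{j,i}(P_{i,k}-L_{i,k})$. Use \eqref{F1} in the first term, and $L_{j,i}\le P_{j,i}$ in the second. This gives
\begin{equation}\label{rank}
\|L_{j,k}\phi-\pi_k(\phi)\,u_j\|\le C\eta\|\phi\|,\qquad\text{where }u_j:=L_{j,j+2m}1\in[0,1].
\end{equation}

Define
$$h_j:=\frac{L_{j,n}1}{\pi_j(L_{j,n}1)},\qquad z_{j,k}:=\pi_j(L_{j,k}h_k),$$
so that $L_{j,k}h_k=z_{j,k}h_j$. We claim that for all $j\le k\le n$ with $k-j\le8m$,
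\begin{equation}\label{h}
h_j\le1+C\eta V_j,\qquad h_j(\emptyset)\ge1-C\eta,\qquad1-C\eta\le z_{j,k}\le1.
\end{equation}
Indeed, if $\|h_k\|\le2$, the bounds on $z_{j,k}$ follow from \eqref{F2}, since $\pi_k(h_k)=1$. This applies to $h_n=1$, and gives the bounds on $h_j$ when $j>n-4m$. For smaller $j$ we argue by backward induction. By \eqref{rank} with $k=j+4m$, we have $\|z_{j,k}h_j-u_j\|\le C\eta$. Also $u_j(\emptyset)\ge1-C\eta$, by \eqref{F2}. This gives the bounds on $h_j$, and in particular $\|h_j\|\le2$, which continues the induction.

For a function $F$ of the steps up to time $k$, the model with memory $t$ is given by
\begin{equation}\label{doob}
\bE'_{j,x}[F]=\frac{\bE_{j,x}[e^{-W_{j,k}}F\,h_k(\xi_k)]}{z_{j,k}\,h_j(x)}.
\end{equation}
We choose
$$V_j':=\frac{1+V_j/4}{h_j}.$$
The constant term in the numerator, together with the factor $1/4$, is what restores the bound in (G0) at each scale. By \eqref{h}, $V'_j\ge1$ and $V_j'(\emptyset)\le2$. The $V_j'$ are uniformly bounded, because changing $x$ affects $L_{j,n}1(x)$ by a factor at most $e^{Cm^2}$.

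Let $4m\le k-j\le8m$ and $|\phi|\le V_k'$. Then $\|h_k\phi\|\le2$ and $|\pi_k(h_k\phi)|\le3/2$. Apply \eqref{rank} to $h_k\phi$ and to $h_k$, and use $V_j/h_j\le4V_j'$. We obtain
\begin{equation}\label{contr}
\big|\bE'_{j,x}[\phi(\xi_k)]-\pi_k(h_k\phi)\big|\le C\eta V_j'(x).
\end{equation}
Taking $\phi=V_k'$ shows that $\sup_k\pi'_k(V_k')\le\frac32+C\eta\sup_j\pi_j'(V_j')$. So this supremum is at most $2$, which completes (G0).

Integrating \eqref{contr} against $\pi_j'$ now allows us to replace $\pi_k(h_k\phi)$ by $\pi_k'(\phi)$, at the cost of tripling the constant. We choose $K$ so that the resulting factor is at most $2^{-8}$. Iterating over windows of length between $4m$ and $8m$ then proves (G1) for $k-j\ge4m$.

If $m\le k-j<4m$, then $P_{j,k}V_k\le2+C\eta V_j$, by (G1) for memory $s$. By \eqref{doob}, it follows that $\bE'_{j,x}[V_k']\le2V_j'(x)$. The left-hand side of (G1) is then at most $4V_j'(x)$, which is enough.

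\subsection{The moment bounds}
For $m/2\le k-j\le3m$, consider the finite measure
$$\mathbf M:=\frac{V_k}{V_j(x)}\,\mathbf P_{j,x}.$$
By \eqref{doob} and \eqref{h}, every $F\ge0$ which depends on $X_{(j,k]}$ satisfies $\bE'_{j,x}[FV_k']\le10\,\mathbf M(F)\,V_j'(x)$. So it suffices to prove that $\mathbf M(F)\le C_0$ for the two functions in (G2). The point is that this bound must not depend on $A$.

Let $R=\lfloor K^{(d-\alpha)/(5d)}\rfloor$ and $\rho=R^2\sigma_s\le\sigma_m$. We first show that for every interval $J\subset(j,k]$,
\begin{equation}\label{M1}
\mathbf M\big(e^{|S(J)|/\sigma_m}\big)\le C_0,
\end{equation}
and that if $|J|\ge m/2$, then for all $y\in\R^d$ and $r\ge\rho$,
\begin{equation}\label{M2}
\mathbf M\big(e^{|S(J)|/\sigma_m};\ |S(J)-y|\le r\big)\le C_0(r/\sigma_m)^d+K^{-d}.
\end{equation}

Let $J'$ be $J$ with $Rs$ steps removed at each end, or $J'=\emptyset$ if $|J|\le3Rs$. By Lemma \ref{lem.mom}(ii),
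$$\mathbf M\big(e^{2|S(J)|/\sigma_m}\big)\le C,\qquad\mathbf M\big(|S(J)-S(J')|>\rho\big)\le Ce^{CR-cR^2}.$$
By (G1), used once on each side of $J'$, the law of $X_{J'}$ under $\mathbf M$ is within $C2^{-R}$ of its law under $(\pi_k(V_k)/V_j(x))\bar\mu$. The prefactor here is at most $2$. Since $\Lambda_s$ is large in terms of $K$, Lemma \ref{lem.gauss}(iii) applies with memory $s$. By Strassen's theorem, it couples $S(J')$ under $\bar\mu$ with $\sqrt{D_s|J'|}\,\NN$, so that they differ by at most $\rho$ outside an event of probability $K^{-3d}$.

Thus, after discarding from $\mathbf M$ a part of mass at most $CK^{-3d}$, the vector $S(J)$ is within $2\rho$ of a vector whose law is at most twice that of $\sqrt{D_s|J'|}\,\NN$. By the Cauchy--Schwarz inequality, the discarded part contributes at most $K^{-d}$ to \eqref{M1} and \eqref{M2}. The variance $D_s|J'|$ is at most $6\sigma_m^2$, and it is at least $\sigma_m^2/8$ when $|J|\ge m/2$. Both estimates now follow from the form of the Gaussian density.

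It remains to treat $F=e^{|S(J)|/\sigma_m}\sigma_m^\alpha\langle\Gamma\rangle^{-\alpha}$, where $\Gamma=S(J)-y$ and $|J|\ge m$. Use \eqref{M1} on $\{|\Gamma|>\sigma_m\}$, and \eqref{M2} on dyadic shells inside it. Since $\alpha<d$, we get
$$\mathbf M(F;\ |\Gamma|>\rho)\le C_0+CK^{\alpha/2-d}.$$

For the singular part, write $J=J_1\cup J_2$, where $J_2$ consists of the last $s$ steps of $J$. Let $i$ be the right end of $J_1$. If $|\Gamma|\le\rho$, then $|S(J_1)-y|\le2\rho$ or $|S(J_2)|>\rho$. Condition on the steps up to time $i$, and apply \eqref{G2long} with memory $s$ to $J_2$. As $\sigma_m\ge2\sigma_s$, the conditional expectation of $F\,\mathbf 1\{|\Gamma|\le\rho\}V_k$ is at most
$$CK^{\alpha/2}\,e^{|S(J_1)|/\sigma_m}\Big(\mathbf 1\{|S(J_1)-y|\le2\rho\}+e^{-R^2/2}\Big)V_i .$$
Now apply \eqref{M1} and \eqref{M2} to $J_1$, in the window $(j,i]$. This gives
$$\mathbf M(F;\ |\Gamma|\le\rho)\le CK^{\alpha/2}\big(R^{2d}K^{-d/2}+K^{-d}+e^{-R^2/2}\big).$$
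By the choice of $R$, the right-hand side is at most $1$ for large $K$. Hence (G2) holds with $A=10C_0$, for a suitable $C_0$, and the induction is complete. \hfill$\square$

\section{Proofs of the theorems}
Let $\beta\le\beta_0$. By Proposition \ref{prop.ind}, the results of Sections 4 and 5 hold for every $m$. Constants may now depend on $K$ and $m_0$, but still not on $\beta$.

\subsection{The diffusion constant and the charge}
When $\lambda=4$, one has $g_m=\beta/D_{m-1}^2$, and Proposition \ref{prop.flow} reads
\begin{equation}\label{flow4}
\frac d{dt}D_t^2=\frac{8\beta}{dm}\big(a\mm q_t^2+\OO(\Lambda_m^{-c})\big).
\end{equation}
In particular $D_t^2\ge c\beta\log(t/m_0)$ for $t\ge m_0$. When $\lambda>4$, the series $\sum g_m/m$ converges, so $D_t$ tends to some $D\in(0,\infty)$. In both cases, for $m\ge2$,
\begin{equation}\label{gsmall}
g_m\le\frac C{\log m},\qquad\sum_{k\ge m}\frac{g_k\Lambda_k^{-c}}k\le\frac C{(\log m)^{c'}}.
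\end{equation}

We now show that $q_t$ converges. Fix $t$, let $\ell=\lfloor m^{1/8}\rfloor$, and let $u\in[t,t^2]$ and $k=\lceil u\rceil$. By \eqref{short}, decreasing $\beta_0$ if necessary, $|q_u-\mu_u(\chi_\ell)|\le Cm^{-1/10}$.

By translation invariance, $\mu_u(\chi_\ell)=\mu_u(\bar\chi)$, where $\bar\chi$ is the average of $k$ consecutive translates of $\chi_\ell$. By Lemma \ref{lem.gauss}(i), the variance of $\bar\chi$ is $\OO(1/\Lambda_k)$. Since $\bar\chi$ is bounded, \eqref{Lp} and \eqref{dav} give
$$|\cov_{\mu_u}(\bar\chi,U_I)|\le C\Lambda_k^{-c}e^{-cr}\sigma_k^{-\lambda}$$
when $I$ has length $k$ and is at distance $rk$ from the steps on which $\bar\chi$ depends. So by \eqref{diff}, $|\partial_u\mu_u(\chi_\ell)|\le Cg_k\Lambda_k^{-c}/k$. With \eqref{gsmall}, we get $|q_u-q_t|\le C(\log t)^{-c}$ for all $u\in[t,t^2]$.

Summing along $t,t^2,t^4,\dots$, we see that $q_t$ converges to a limit $q$, uniformly in $\beta\in[0,\beta_0]$. When $\lambda=4$, \eqref{flow4} therefore yields
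\begin{equation}\label{Dn}
D_n^2=\frac1{d^2}+(1+o(1))\,\frac{8a\beta q^2}{d(d-2)(d-4)}\,\log n .
\end{equation}
For the capacity in dimension $6$, the coefficient of $\log n$ is $\beta q^2/\pi^3$.

\subsection{The partition function}
We return to \eqref{bdry}. By Lemma \ref{lem.gauss}(ii), Lemma \ref{lem.mix} and \eqref{Lp}, the term indexed by $I$ is $\OO(\Lambda_m^{-c}e^{-cr}\sigma_m^{-\lambda})$ when $I$ is at distance $rm\ge m/\Lambda_m$ from the ends. There are $\OO(m/\Lambda_m)$ other terms, each of size $\OO(\sigma_m^{-\lambda})$. Comparing the two formulas of Proposition \ref{prop.flow}, we get, uniformly in $n\ge m$,
$$\partial_t\Big(\log Z_{t,n}-n\omega_t-\frac d\lambda\log D_t\Big)=\OO\Big(\frac{g_m\Lambda_m^{-c}}m\Big).$$
The right-hand side is integrable in $t$, by \eqref{gsmall}. For fixed $t$, the left-hand side converges as $n\to\infty$, since each end of $(0,n]$ contributes a convergent series to \eqref{bdry}. Integrate over $t\in[0,n]$. By dominated convergence,
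$$\log Z_{n,n}-n\omega_n-\frac d\lambda\log D_n$$
has a finite limit.

Moreover $\omega_t$ decreases to a limit $\omega$, and by \eqref{diff} and \eqref{gsmall},
$$0\le n(\omega_n-\omega)\le Cn\sum_{k>n}\frac{g_k}{k^2}\le\frac C{\log n}.$$
Hence, for some $C'_\beta>0$,
\begin{equation}\label{Zn}
Z_{n,n}\sim C'_\beta\,D_n^{d/\lambda}\,e^{n\omega}.
\end{equation}

In the setting of Theorem D, $Z_n=Z_{n,n}$ and $f=\omega$. For the capacity, $Z_n=e^{\beta(n+1)/G(0)}Z_{n,n}$, so $f=\beta/G(0)+\omega$. In that case $q_t$ is the derivative in $\beta$ of $\beta/G(0)+\omega_t$, and it converges uniformly. Therefore $f$ is continuously differentiable on $[0,\beta_0]$, with $f'=q\ge\gamma_d$.

Together, \eqref{Dn} and \eqref{Zn} prove Theorem B, and the statements on $Z_n$ in Theorems C and D.

\subsection{The invariance principle}
We show that, under $Q_n$, the process $(S_{\lfloor nu\rfloor}/\sqrt{nD_n})$ converges to $B$. By \eqref{gsmall}, $\Lambda_n\to\infty$. Apply Lemma \ref{lem.gauss}(iii) with $t=n$ and $T=J_0=(0,n]$, successively to the intervals of a subdivision. This gives convergence of the finite-dimensional distributions.

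For tightness, let $J\subset(0,n]$ have length $k\ge n^{1/3}$, and let $E=\{|S(J)|>r\sigma_k\}$. By \eqref{G2long}, $\mu_{k,(0,n]}(E)\le Ce^{-r}$. If $E$ is not empty, put
$$\psi(t)=1+\log\frac1{\mu_{t,(0,n]}(E)},\qquad k\le t\le n.$$
Lemma \ref{lem.diff}(ii) gives $\dot\psi\ge-C\psi\,g_m/m$. By \eqref{gsmall}, the sum of $g_m/m$ over $n^{1/3}\le m\le n$ is bounded. Hence $\psi(n)\ge c\,\psi(k)$, that is, $Q_n(E)\le Ce^{-cr}$. Since $D_t$ is increasing for $t\ge m_0$, we deduce that
$$Q_n\big(|S(J)|^4\big)\le C\,(kD_n)^2\qquad\text{whenever }k\ge n^{1/3}.$$
Over shorter intervals the walk moves by at most $n^{1/3}=o(\sqrt{nD_n})$. Tightness follows from Kolmogorov's criterion, and the same bound with $k=n$ gives convergence of the second moment.

When $\lambda=4$ we substitute \eqref{Dn}, and when $\lambda>4$ we use $D_n\to D$. This completes the proofs of Theorems A, C and D. \hfill$\square$

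\end{document}
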